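\documentclass[11pt]{amsart}
\usepackage{enumerate, amsmath, amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{corintro}[theoremintro]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\PGL}{\mathsf{PGL}}
\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
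\newcommand{\ra}{\rangle}
\newcommand{\inv}{^{-1}}
\newcommand{\bd}{\partial}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rist}{rst}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[Uncountably many doubly transitive simple groups]{Uncountably many simple groups acting doubly transitively on the boundary of a tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{tree, totally disconnected locally compact group, simple group, doubly transitive group, local isomorphism, modular representation}
\subjclass[2020]{20E08, 22D05, 20E32, 22E50}

\begin{abstract}
Closed automorphism groups of locally finite trees that are doubly transitive on the boundary play the part of rank one Lie groups among totally disconnected groups. For most degrees they were classified by Radu, and the list is countable. Caprace and Radu raised the question whether some tree, in particular the trivalent one, carries uncountably many topologically simple groups of this kind.

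We show that it is so for the regular tree of degree $q+1$, for every prime power $q$. The groups we construct form a chain indexed by a real interval, they all contain $\PSL_2(\FF_q(\!(t)\!))$, and no two of them are locally isomorphic. They are defined by linear conditions on the way in which an automorphism is assembled from M\"obius transformations. There are uncountably many such conditions because the relevant modules in characteristic $p$ are self-replicating.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The structure theory of locally compact groups leads to the class $\mS$ of totally disconnected locally compact groups that are non-discrete, compactly generated and topologically simple; see \cite{CRW}. This class is now known to be very large. Smith \cite{Smith} found uncountably many isomorphism classes in it, and Castellano \emph{et al.}\ \cite{Many} have recently found uncountably many local isomorphism classes. Both constructions take place on trees with vertices of infinite degree, where one of uncountably many given groups can be inserted as a local action. They leave open the possibility that the members of $\mS$ closest to Lie groups can still be listed.

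The natural test case is that of rank one. Let $T$ be a locally finite tree whose vertices have degree at least $3$. We write $\mS_T$ for the set of topologically simple closed subgroups of $\Aut(T)$ that are doubly transitive on the boundary $\bd T$. These groups belong to $\mS$, and their systematic study goes back to Burger and Mozes \cite{BM1}. The standard examples are the following:
\begin{itemize}
\item simple algebraic groups of rank one over local fields;
\item complete Kac--Moody groups of rank two over finite fields;
\item groups obtained by prescribing the action on balls of a fixed radius, as in \cite{BM1}, \cite{BEW} and \cite{Radu}.
\end{itemize}
Each of these families is countable up to isomorphism. Moreover, Radu \cite{Radu} classified the groups in $\mS_T$ when all degrees are at least $6$ and all local actions contain the alternating group, and he obtained a countable list. For a set of integers $d$ of density one, his theorem describes the whole of $\mS_{T_d}$, where $T_d$ is the regular tree of degree $d$. Caprace and Radu \cite{CR} then showed that the isomorphism classes in $\mS_T$ form a compact Hausdorff space. In the introduction to that paper they raise the question whether this space is uncountable for some $T$, and they single out the trivalent tree. As far as we know, the question has remained open. Our main result answers it, for the trivalent tree among others.

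Two totally disconnected locally compact groups are called \textbf{locally isomorphic} if some compact open subgroup of the first is isomorphic to a compact open subgroup of the second.

\begin{theoremintro}\label{thmi:Main}
Let $q$ be a power of a prime $p$ and let $T = T_{q+1}$. There is a family $(N_\lambda)_{0 \leq \lambda < 1}$ of groups in $\mS_T$ with the following properties.
\begin{enumerate}[\rm (i)]
\item Each $N_\lambda$ contains $\PSL_2(\FF_q(\!(t)\!))$ and has an open pro-$p$ subgroup.
\item If $\lambda < \lambda'$, then $N_{\lambda'}$ is a proper subgroup of $N_\lambda$.
\item If $\lambda \neq \lambda'$, then $N_\lambda$ and $N_{\lambda'}$ are not locally isomorphic.
\end{enumerate}
In particular $\mS_T$ has exactly $2^{\aleph_0}$ isomorphism classes and exactly $2^{\aleph_0}$ local isomorphism classes.
\end{theoremintro}

Simplicity is the point here. Uncountably many doubly transitive groups can be obtained by adjoining field automorphisms to $\PGL_2(\FF_q(\!(t)\!))$, but they all have the same simple normal subgroup.

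Theorem~\ref{thmi:Main} shows that the bound on the degree in Radu's theorem is sharp. It also shows that the conclusion of \cite{Many} already holds within a very restricted part of $\mS$.

\begin{corintro}\label{cori}
\leavevmode
\begin{enumerate}[\rm (i)]
\item Let $d \geq 3$. The groups in $\mS_{T_d}$ whose local action at every vertex contains $\Alt(d)$ fall into countably many isomorphism classes if and only if $d \geq 6$.
\item The automorphism group of the trivalent tree has $2^{\aleph_0}$ closed cocompact subgroups that belong to $\mS$, have the Howe--Moore property, and are pairwise not locally isomorphic.
\end{enumerate}
\end{corintro}

Our approach is modelled on the work of Caprace and De Medts \cite{CDM}, who compared the local action of a group on a tree with its local structure as a topological group. They use Tits' independence property to assemble automorphisms from independent pieces. They then control the isomorphisms between open subgroups by making them act on the boundary and following the restricted stabilisers. We apply both ideas to a group with a weaker form of independence.

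Put $\FF = \FF_q$, $K = \FF(\!(t)\!)$ and $G = \PGL_2(K)$, acting on its Bruhat--Tits tree $T$. Let $H$ be the group of automorphisms of $T$ that agree with an element of $G$ on each ball of radius $10$; this is the $10$-closure of $G$ in the sense of Banks, Elder and Willis \cite{BEW}. For $h \in H$, the discrepancy between the elements of $G$ that occur at adjacent vertices gives a function on the edge set $E$, with values in $\FF$. By independence, every function arises. Each $H$-submodule $C$ of the permutation module $\FF[E]$ therefore imposes a system of linear conditions on $h$. (Radu's groups are defined in a comparable way, by conditions on the signatures of the local permutations.)

\begin{theoremintro}\label{thmi:Correspondence}
There is an inclusion-reversing map $C \mapsto N_C$ from the set of $H$-submodules of $\FF[E]$ to $\mS_T$ such that $\PSL_2(K) \leq N_C \leq H$. If $C \subseteq C'$ and $\PSL_2(K)$ acts non-trivially on $C'/C$, then $N_C$ and $N_{C'}$ are not locally isomorphic.
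\end{theoremintro}

It remains to find many submodules. By an \textbf{induced module} we mean an $\FF[G]$-module induced from a non-zero finite-dimensional module of a vertex stabiliser that factors through the local action. The group $H$ acts naturally on such a module, and $\FF[E]$ contains one. These modules are self-replicating in the following sense.

\begin{theoremintro}\label{thmi:Replication}
Every induced module $P$ has $H$-submodules $A \subseteq A' \subseteq P$ such that both $A$ and $A'/A$ are isomorphic, as $H$-modules, to induced modules.
\end{theoremintro}

Iteration gives a chain of submodules indexed by a real interval, and Theorem~\ref{thmi:Main} follows.

\begin{remark*}
For $G$-modules, the phenomenon behind Theorem~\ref{thmi:Replication} is familiar in the mod~$p$ representation theory of $\GL_2$. The universal supersingular modules of Barthel and Livn\'e \cite{BL} are irreducible over $\QQ_p$, by Breuil \cite{Breuil}. Over other local fields they are much larger; see \cite{BP}, \cite{Schraen} and, for positive characteristic, \cite{Hu}. The vector that drives our proof is of the same kind as the Iwahori invariants found by Schein \cite{Schein} and Hendel \cite{Hendel}. We use none of these results, and give a direct proof. What matters for us is that the maps involved have bounded range on the tree. They are then equivariant under the single group $H$, and so are all their iterates.
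\end{remark*}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec:prel}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Trees and doubly transitive groups}

From now on $T = T_{q+1}$, with vertex set $V$ and edge set $E$. Groups act on the left, and $\Aut(T)$ has the topology of pointwise convergence on $V$. The ball of radius $n$ about $v$ is $B(v,n)$, and its pointwise stabiliser in a group $L \leq \Aut(T)$ is $L_v^{[n]}$.

An \textbf{arc} is an ordered pair $a = (v,w)$ of adjacent vertices; its origin is $v$, and its reverse is $\bar a = (w,v)$. We put
\[ V_n(a) = \{ u \in V \mid d(u,w) = n,\ d(u,v) = n+1 \}, \qquad T_a = \bigcup_{n \geq 0} V_n(a). \]
A base vertex $o$ is chosen below. The \textbf{level} of $v$ is $|v| = d(o,v)$, and the words child, descendant and ancestor refer to the root $o$. An arc $(v,w)$ is \textbf{outward} if $w$ is a child of $v$. A \textbf{sibling set} is the set of the $q$ children of a vertex other than $o$; equivalently, it is a set $V_1(a)$ with $a$ outward.

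For a topological group $L$, let $L^{(\infty)}$ be the intersection of its open subgroups of finite index. This is a closed normal subgroup, and $L_1 \leq L_2$ implies $L_1^{(\infty)} \leq L_2^{(\infty)}$.

\begin{theorem}[{Burger--Mozes \cite[Lemma~3.1.1 and Proposition~3.1.2]{BM1}}]\label{thm:BM}
Let $L \leq \Aut(T)$ be closed and doubly transitive on $\bd T$. Then $L^{(\infty)}$ is topologically simple and doubly transitive on $\bd T$.
\end{theorem}

\subsection{The tree of $\PGL_2$}

Let $\OO = \FF[\![t]\!]$. For $\mu \in \OO$, the coefficient of $t^i$ in $\mu$ is denoted by $\mu_i$. We use the usual model of the Bruhat--Tits tree \cite[Ch.~II]{Serre}. The vertices are the discs $\mu + t^n\OO$ with $\mu \in K$ and $n \in \ZZ$, and each disc is adjacent to its $q$ maximal proper subdiscs. The boundary is $K \cup \{\infty\}$, on which $G = \PGL_2(K)$ acts by M\"obius transformations. The group $G$ is closed in $\Aut(T)$, transitive on arcs and doubly transitive on $\bd T$. Its subgroup $\PSL_2(K)$ is infinite, simple and transitive on edges.

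Put $o = \OO$, $o' = t\inv\OO$ and $a_0 = (o',o)$. Then $G_o = \PGL_2(\OO)$, and $V_n(a_0)$ is the set $\OO/t^n\OO$. We shall use the elements
\[ g_b(\xi) = b + t\xi, \quad u_b(\xi) = \xi + b, \quad d_b(\xi) = b\xi, \quad \omega(\xi) = \frac1\xi, \quad \iota(\xi) = \frac{1}{t\xi} \]
of $G$, where $b \neq 0$ in the case of $d_b$. The involution $\iota = \omega g_0$ reverses $a_0$. The arcs with origin $o$ are $\iota a_0$ and the arcs $g_b a_0$ with $b \in \FF$.

Write $\mm(\alpha,\beta,\gamma)$ for the map $\xi \mapsto (\alpha\xi+\beta)/(\gamma\xi+1)$. The stabiliser of $a_0$ in $G$ is
\[ I = \{ \mm(\alpha,\beta,\gamma) \mid \alpha \in \OO^\times,\ \beta \in \OO,\ \gamma \in t\OO \}. \]
For $n \geq 1$, the group $G_o^{[n]}$ is the pro-$p$ subgroup of $I$ given by $\alpha - 1, \beta, \gamma \in t^n\OO$. If $g = \mm(\alpha,\beta,\gamma) \in I$ and $\xi, \eta \in \OO$, a direct calculation gives
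\begin{gather}
g'(\xi) = \frac{\alpha - \beta\gamma}{(\gamma\xi+1)^2}, \qquad g(\xi+\eta) \equiv g(\xi) + g'(\xi)\eta \pmod{\eta^2\OO}, \label{eq:Taylor}\\
\iota g \iota = \mm(\alpha\inv,\ t\inv\alpha\inv\gamma,\ t\alpha\inv\beta). \label{eq:iota}
\end{gather}
In particular the residue of $g'(\xi)$ modulo $t$ is $\alpha_0$ for every $\xi \in \OO$. We denote it by $\eps(g)$. By the chain rule, $\eps \colon I \to \FF^\times$ is a continuous homomorphism.

For an arc $a = (v,w)$, let $D_a = G_v^{[9]} \cap G_w^{[9]}$. This group contains $G_v^{[10]}$ and $G_w^{[10]}$. The next lemma shows that it is not generated by them.

\begin{lemma}\label{lem:theta}
There are surjective homomorphisms $\theta_a \colon D_a \to (\FF,+)$, one for each arc $a = (v,w)$, such that:
\begin{enumerate}[\rm (i)]
\item $\theta_{ga}(gsg\inv) = \theta_a(s)$ for all $g \in G$ and $s \in D_a$;
\item $\theta_{\bar a} = -\theta_a$;
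\item $\theta_a$ vanishes on $G_v^{[10]}$ and on $G_w^{[10]}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $G_{o'}^{[9]} = \iota G_o^{[9]}\iota$, formula \eqref{eq:iota} shows that $D_{a_0}$ consists of the elements $s = \mm(\alpha,\beta,\gamma)$ with $\alpha - 1, \beta \in t^9\OO$ and $\gamma \in t^{10}\OO$. Put $\theta(s) = \alpha_9$. By \eqref{eq:Taylor},
\[ s'(\xi) \equiv 1 + \theta(s)t^9 \pmod{t^{10}} \qquad \text{for all } \xi \in \OO. \]
Hence $\theta$ is a homomorphism, and it is clearly onto.

Let $g \in I$, $s \in D_{a_0}$ and $\xi \in \OO$. We have $s(\xi) \equiv \xi$ modulo $t^9$. The parameter $\gamma$ of $g$ is divisible by $t$, so \eqref{eq:Taylor} gives $g'(s(\xi)) \equiv g'(\xi)$ modulo $t^{10}$. Therefore
\[ (gsg\inv)'(g(\xi)) = g'(s(\xi))\, s'(\xi)\, g'(\xi)\inv \equiv s'(\xi) \pmod{t^{10}}. \]
Thus $\theta$ is invariant under conjugation by $I$. There is then a unique family $(\theta_a)$ satisfying (i) with $\theta_{a_0} = \theta$. By \eqref{eq:iota} we have $\theta(\iota s\iota) = -\theta(s)$, which gives (ii). Finally $\theta$ vanishes on $G_o^{[10]}$, and (iii) follows from (i) and (ii).
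\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Groups with a prescribed action on balls}\label{sec:groups}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Independence}

\begin{defn}
An \textbf{atlas} for $h \in \Aut(T)$ is a family $(h_v)_{v \in V}$ of elements of $G$ such that $h$ and $h_v$ agree on $B(v,10)$ for each $v$. We let $H$ be the set of automorphisms that have an atlas.
\end{defn}

Each $h_v$ is unique up to right multiplication by $G_v^{[10]}$. If $(h_v)$ and $(k_v)$ are atlases for $h$ and $k$, then $(h_{kv}k_v)$ is an atlas for $hk$, and $(h_{h\inv v}\inv)$ is one for $h\inv$. So $H$ is a subgroup of $\Aut(T)$. It is closed and contains $G$.

If $a = (v,w)$ is an arc, then $B(v,10) \cap B(w,10)$ contains $B(v,9) \cup B(w,9)$, and hence $h_v\inv h_w \in D_a$. There is no other constraint on an atlas; this is the form of independence that we need.

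\begin{lemma}\label{lem:glue}
Let $(h_v)_{v \in V}$ be a family in $G$ such that $h_v\inv h_w \in D_a$ for every arc $a = (v,w)$. Then $h \colon v \mapsto h_v(v)$ is an element of $H$ with atlas $(h_v)$.
\end{lemma}

\begin{proof}
Let $u \in B(v,10)$, and let $v = v_0, \dots, v_n = u$ be the geodesic from $v$ to $u$. For $i < n$, the element $h_{v_i}\inv h_{v_{i+1}}$ fixes $B(v_{i+1},9)$, which contains $u$. Hence $h_v(u) = h_u(u) = h(u)$. Thus $h$ agrees with $h_v$ on $B(v,10)$. In particular $h$ is a covering map from $T$ to $T$, so it is an automorphism.
\end{proof}

\begin{lemma}\label{lem:prop}
The open subgroup $H_o^{[1]}$ of $H$ is a pro-$p$ group.
\end{lemma}

\begin{proof}
Let $n \geq 1$ and $h \in H_o^{[n]}$. For each vertex $v$ of level $n-1$, the element $h_v$ lies in the pro-$p$ group $G_v^{[1]}$. So $h$ induces a permutation of $p$-power order on $B(v,2)$. These balls contain all vertices of level $n+1$. Hence $H_o^{[n]}/H_o^{[n+1]}$ is a $p$-group.
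\end{proof}

\subsection{The discrepancy cocycle}

For $h \in H$, define a function $c(h) \colon E \to \FF$ by
\[ c(h)(\{v,w\}) = \theta_{(v,w)}(h_v\inv h_w). \]
By Lemma~\ref{lem:theta}(ii) and (iii), this depends neither on the order of $v$ and $w$ nor on the atlas. Let $\FF[E]$ be the vector space with basis $E$. We identify $\FF^E$ with its full dual space and write $\la \cdot, \cdot \ra$ for the pairing.

\begin{prop}\label{prop:cocycle}
The map $c \colon H \to \FF^E$ is continuous and surjective, and it vanishes on $G$. For all $h, k \in H$ and $m \in \FF[E]$,
\begin{equation}\label{eq:cocycle}
\la c(hk), m\ra = \la c(h), km\ra + \la c(k), m\ra.
\end{equation}
\end{prop}

\begin{proof}
The value of $c(h)$ at an edge depends only on the restriction of $h$ to a finite set, so $c$ is continuous. An element of $G$ has a constant atlas, so $c$ vanishes on $G$. For an arc $(v,w)$ we have
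\[ (h_{kv}k_v)\inv (h_{kw}k_w) = k_v\inv \bigl(h_{kv}\inv h_{kw}\bigr) k_v \cdot k_v\inv k_w. \]
As $k_v$ maps $(v,w)$ to $(kv,kw)$, Lemma~\ref{lem:theta}(i) gives \eqref{eq:cocycle}.

Now let $f \in \FF^E$. Put $h_o = 1$, and define the other $h_w$ by induction on the level: for an outward arc $a = (v,w)$, choose $s \in D_a$ with $\theta_a(s) = f(\{v,w\})$ and put $h_w = h_v s$. Lemma~\ref{lem:glue} provides $h \in H$ with $c(h) = f$.
\end{proof}

\subsection{Going from submodules to simple groups}

\begin{defn}
For an $H$-submodule $C$ of $\FF[E]$, put
\[ H_C = \{ h \in H \mid \la c(h), m\ra = 0 \text{ for all } m \in C \} \qquad\text{and}\qquad N_C = H_C^{(\infty)}. \]
\end{defn}

By Proposition~\ref{prop:cocycle}, the set $H_C$ is a closed subgroup of $H$ containing $G$. So the definition of $N_C$ makes sense, and $G$ normalises $N_C$.

\begin{prop}\label{prop:NC}
Let $C \subseteq C'$ be $H$-submodules of $\FF[E]$. Then:
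\begin{enumerate}[\rm (i)]
\item $N_C$ belongs to $\mS_T$ and contains $\PSL_2(K)$;
\item $N_{C'} \leq N_C$;
\item if $N_{C'} = N_C$, then $\PSL_2(K)$ acts trivially on $C'/C$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) The group $H_C$ is doubly transitive on $\bd T$ because it contains $G$. Hence $N_C \in \mS_T$ by Theorem~\ref{thm:BM}. The infinite simple group $\PSL_2(K)$ lies in every subgroup of finite index of $H_C$, and so it lies in $N_C$.

(ii) This follows from $H_{C'} \leq H_C$.

(iii) Let $s \in \PSL_2(K)$, $m \in C'$ and $h \in H_C$. The element $k = hsh\inv$ belongs to $N_C = N_{C'} \leq H_{C'}$. Applying \eqref{eq:cocycle} to both sides of $kh = hs$, we get
\[ \la c(h), m\ra = \la c(kh), m\ra = \la c(hs), m\ra = \la c(h), sm\ra. \]
Since $c$ is surjective, $c(H_C)$ is the whole annihilator of $C$ in the dual of $\FF[E]$. Therefore $sm - m \in C$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
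\section{Self-replicating modules}\label{sec:modules}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Induced modules}

All modules are vector spaces over $\FF$.

\begin{defn}
Let $\sigma$ be a non-zero finite-dimensional $G_o$-module on which $G_o^{[1]}$ acts trivially. The associated \textbf{induced module} is
\[ P = \ind\sigma = \FF[G] \otimes_{\FF[G_o]} \sigma = \bigoplus_{v \in V} P_v, \qquad\text{where } P_{go} = g \otimes \sigma. \]
The \textbf{support} of $m \in P$ is the finite set of vertices at which $m$ has a non-zero component. If $m \neq 0$, the vertices of maximal level in the support form the \textbf{top} of $m$.
\end{defn}

The group $G_v^{[1]}$ acts trivially on $P_v$. We may therefore let $h \in H$ act on $P_v$ as $h_v$ does. By the formula for an atlas of a product, this defines an action of $H$ on $P$ extending that of $G$. If $w \in B(v,9)$, then $h_v$ and $h_w$ agree on $B(w,1)$, and so they act in the same way on $P_w$. Hence
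\begin{equation}\label{eq:range}
hm = h_v m \qquad \text{whenever $m \in P$ is supported in $B(v,9)$.}
\end{equation}

\subsection{Arc vectors}

\begin{defn}
Let $s \in \ZZ$. A vector $x$ in a $G$-module is an \textbf{arc vector of weight $s$} if $gx = \eps(g)^s x$ for all $g \in I$.
\end{defn}

We shall work with the two elements
\[ S_0 = \sum_{b \in \FF} g_b \qquad\text{and}\qquad S_1 = \sum_{b \in \FF} b\, g_b \]
of the group algebra $\FF[G]$. For $\mu \in \OO/t^n\OO$, the product $g_{[\mu]} = g_{\mu_0} g_{\mu_1} \cdots g_{\mu_{n-1}}$ is the map $\xi \mapsto \sum_{i<n}\mu_i t^i + t^n\xi$. It sends $o$ to the vertex $\mu \in V_n(a_0)$. If $g \in I$, then $g_{[g\mu]}\inv\, g\, g_{[\mu]}$ fixes $a_0$, and by the chain rule it has the same image under $\eps$ as $g$. Thus, for an arc vector $x$ of weight $s$, the vectors $x_\mu = g_{[\mu]}x$ satisfy
\begin{equation}\label{eq:perm}
g x_\mu = \eps(g)^s x_{g\mu} \qquad (g \in I,\ \mu \in \OO/t^n\OO).
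\end{equation}
Taking $n = 1$, we see that $S_0x$ is again an arc vector of weight $s$.

The universal arc vector of weight $s$ is the generator $\ee = 1 \otimes 1$ of the module $M_s = \FF[G] \otimes_{\FF[I]} \eps^s$. For each arc $a$, choose $\gamma_a \in G$ with $\gamma_a a_0 = a$. Then the vectors $\gamma_a\ee$ form a basis of $M_s$, and $G$ permutes the lines $\FF\gamma_a\ee$ as it permutes the arcs. The lines attached to the arcs with origin $o$ are spanned by
\[ \ee_b = g_b\ee \quad (b \in \FF) \qquad\text{and}\qquad \ee_\infty = \iota\ee. \]
Let $r$ be the integer with $1 \leq r \leq q-1$ and $r \equiv 2s \pmod{q-1}$. For a polynomial $f = f_0 + \dots + f_rX^r \in \FF[X]$, put
\[ [f] = \sum_{b \in \FF} f(b)\,\ee_b + (-1)^s f_r\,\ee_\infty. \]
These vectors form a subspace $\sigma_s$ of $M_s$, of dimension $r+1$.

\begin{lemma}\label{lem:sigma}
The space $\sigma_s$ is stable under $G_o$, and $G_o^{[1]}$ acts trivially on it. Every non-zero vector of $\sigma_s$ has non-zero components on at least two of the arcs with origin $o$.
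\end{lemma}

\begin{proof}
The pro-$p$ group $G_o^{[1]}$ acts on each of the lines $\FF\ee_b$ and $\FF\ee_\infty$ by a continuous character with values in $\FF^\times$, hence trivially. The quotient $G_o/G_o^{[1]} = \PGL_2(\FF)$ is generated by $\omega$ and the elements $u_\kappa$ and $d_\kappa$ with $\kappa \in \FF^\times$. We have
\[ u_\kappa\ee_b = \ee_{b+\kappa}, \quad u_\kappa\ee_\infty = \ee_\infty, \quad d_\kappa\ee_b = \kappa^s\ee_{\kappa b}, \quad d_\kappa\ee_\infty = \kappa^{-s}\ee_\infty, \]
by \eqref{eq:perm} and \eqref{eq:iota}. The element $\omega$ exchanges $\ee_0$ and $\ee_\infty$. For $b \neq 0$ we have $\omega g_b = g_{1/b}\,\mm(-b^{-2}, 0, t/b)$, so that $\omega\ee_b = (-1)^s b^{-2s}\ee_{1/b}$. Since $b^{2s} = b^r$ for $b \in \FF^\times$, it follows that
\begin{equation}\label{eq:poly}
u_\kappa[f] = [f(X-\kappa)], \quad d_\kappa[f] = \kappa^s[f(X/\kappa)], \quad \omega[f] = (-1)^s[X^rf(1/X)].
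\end{equation}
This proves the first assertion. The group $G_o$ permutes the $q+1$ lines transitively and $\dim\sigma_s \leq q$. So $\sigma_s$ contains none of these lines, which is the second assertion.
\end{proof}

The translates of $\sigma_s$ at distinct vertices involve disjoint sets of arcs. Their sum in $M_s$ is therefore direct, and we identify it with $\ind\sigma_s$. An arc vector $y$ of weight $s$ in a $G$-module $Q$ defines a $G$-map $M_s \to Q$ with $\ee \mapsto y$. We denote its restriction by
\[ \varphi_y \colon \ind\sigma_s \to Q. \]

\begin{lemma}\label{lem:image}
Let $x$ be an arc vector of weight $s$, let $y = S_0x$, and let $A$ be the image of $\varphi_y$. Then $A$ contains $S_0y$ and $S_0^2S_1y$.
\end{lemma}

\begin{proof}
As $r \geq 1$, we have $S_0y = \varphi_y([1]) \in A$. If $r \geq 2$, then $S_1y = \varphi_y([X]) \in A$, and we are done because $A$ is a $G$-submodule.

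Suppose that $r = 1$. Then $\varphi_y([X]) = S_1y \pm \iota y$, so it suffices to show that $S_0^2\iota y \in A$. We have $g_b\iota = u_b\omega$ and $y = \varphi_x([1])$. Hence \eqref{eq:poly} gives
\[ S_0\iota y = \varphi_x\Bigl(\sum_{b \in \FF} u_b\omega[1]\Bigr) = \pm\varphi_x\Bigl(\Bigl[\sum_{b \in \FF}(X-b)\Bigr]\Bigr). \]
The polynomial $\sum_b (X-b)$ is constant, since $q = 0$ in $\FF$. Thus $S_0\iota y \in \FF y$, and $S_0^2\iota y \in \FF S_0y \subseteq A$.
\end{proof}

The next lemma produces a new arc vector in the quotient. It rests on the fact that there are no carries in $\FF[\![t]\!]$.

\begin{lemma}\label{lem:z}
With the notation of Lemma~\textup{\ref{lem:image}}, the vector
\[ z = S_0^7S_1x = \sum_{\mu \in \OO/t^8\OO} \mu_7\, x_\mu \]
is an arc vector of weight $s-1$ modulo $A$.
\end{lemma}

\begin{proof}
Let $g \in I$. By \eqref{eq:perm},
\[ \eps(g)^s\, g\inv z = \sum_\mu (g\mu)_7\, x_\mu. \]
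Write $\mu = \nu + t^4\eta$, where $\nu$ and $\eta$ are polynomials in $t$ of degree less than $4$, which we also regard as elements of $\OO/t^4\OO$. Then $x_\mu = g_{[\nu]}x_\eta$. By \eqref{eq:Taylor} we have $g\mu \equiv g(\nu) + t^4g'(\nu)\eta$ modulo $t^8$, and therefore
\[ (g\mu)_7 = g(\nu)_7 + g'(\nu)_3\,\eta_0 + g'(\nu)_2\,\eta_1 + g'(\nu)_1\,\eta_2 + \eps(g)\,\eta_3. \]
As $\eta_3 = \mu_7$, the last term contributes $\eps(g)z$ to the sum. Summing the other four terms over $\eta$, we find that $\eps(g)^s g\inv z - \eps(g)z$ is a linear combination of translates, by the elements $g_{[\nu]}$, of
\[ S_0^4x, \qquad S_1S_0^3x, \qquad S_0S_1S_0^2x, \qquad S_0^2S_1S_0x. \]
The first three vectors lie in $\FF[G]S_0y$, and the fourth is $S_0^2S_1y$. By Lemma~\ref{lem:image} they all belong to $A$. Hence $g\inv z \equiv \eps(g)^{1-s}z$ modulo $A$.
\end{proof}

\subsection{Self-replication}

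\begin{proof}[Proof of Theorem~\ref{thmi:Replication}]
Let $P = \ind\sigma$. The group $I$ acts on $P_o = \sigma$ through the affine group of $\FF$. The translations form a $p$-group, so their fixed space is non-zero, and the action of $\FF^\times$ on that space is diagonalisable over $\FF$. Hence $P_o$ contains a non-zero arc vector $x$, of weight $s$ say. Let $y$, $A$ and $z$ be as in Lemmas~\ref{lem:image} and~\ref{lem:z}. We obtain $G$-maps
\[ \varphi = \varphi_y \colon \ind\sigma_s \to P \qquad\text{and}\qquad \psi = \varphi_{z+A} \colon \ind\sigma_{s-1} \to P/A, \]
where $A$ is the image of $\varphi$. Let $A'/A$ be the image of $\psi$. It suffices to prove that $\varphi$ and $\psi$ are injective and $H$-equivariant.

We first record the supports. Each $x_\mu$ is a non-zero vector supported at the single vertex $\mu$. Hence $\gamma_ay$ has support $V_1(a)$, and $\gamma_az$ is supported in $V_8(a)$. If $a$ is outward, then $V_8(a)$ is a union of sibling sets. The coefficient $\mu_7$ vanishes exactly once on each of them, so the support of $\gam_a z$ contains exactly $q-1$ vertices of each.

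Let $m = \sum_a m_a\gamma_a\ee$ be a non-zero element of $\ind\sigma_s$ or of $\ind\sigma_{s-1}$, with $m_a \in \FF$. Let $n$ be the largest level of the origin of an arc $a$ with $m_a \neq 0$. Call such an arc \emph{extremal} if it is outward and its origin has level $n$. At most one arc with a given origin fails to be outward, so extremal arcs exist by Lemma~\ref{lem:sigma}. For $j \geq 1$, the sets $V_j(a)$ with $a$ extremal are pairwise disjoint and lie at level $n+j+1$. For every other arc with $m_a \neq 0$, the vertices of $V_j(a)$ have level at most $n+j$.

Suppose that $m \in \ind\sigma_s$, and take $j = 1$. Then $\varphi(m) = \sum_a m_a\gamma_ay$ is non-zero, and its top is the union of the sets $V_1(a)$ with $a$ extremal. So $\varphi$ is injective, and the top of every non-zero element of $A$ is a union of sibling sets.

Suppose that $m \in \ind\sigma_{s-1}$, and take $j = 8$. Then $\psi(m)$ is represented by $\sum_a m_a\gamma_az$. This vector is non-zero, and its top contains exactly $q-1$ vertices of some sibling set. Since $0 < q-1 < q$, it does not belong to $A$. So $\psi$ is injective.

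Finally, let $h \in H$, and let $m$ be supported at a single vertex $v$, so that $m$ involves only arcs with origin $v$. If $m \in \ind\sigma_s$, then $\varphi(m)$ is supported in $B(v,2)$. By \eqref{eq:range},
\[ \varphi(hm) = \varphi(h_vm) = h_v\varphi(m) = h\varphi(m). \]
Thus $\varphi$ is $H$-equivariant, and $A$ is an $H$-submodule. If $m \in \ind\sigma_{s-1}$, then $\psi(m)$ has a representative supported in $B(v,9)$, and the same calculation shows that $\psi$ is $H$-equivariant.
\end{proof}

\begin{cor}\label{cor:chain}
There are $H$-submodules $C_\lambda$ of $\FF[E]$, for $0 \leq \lambda < 1$, such that whenever $\lambda < \lambda'$ we have $C_\lambda \subseteq C_{\lambda'}$ and $\PSL_2(K)$ acts non-trivially on $C_{\lambda'}/C_\lambda$.
\end{cor}

\begin{proof}
The permutation module $\FF[V]$ is induced from the trivial module. The $H$-map $\FF[V] \to \FF[E]$ sending a vertex to the sum of its edges is injective, as one sees by considering a vertex of maximal level in the support.

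For each finite binary word $u$ we define $H$-submodules $A_u \subseteq A'_u$ of $\FF[E]$ such that $A'_u/A_u$ is isomorphic to an induced module. For the empty word, take $0$ and the image of $\FF[V]$. Given the pair for $u$, Theorem~\ref{thmi:Replication} yields submodules
\[ A_u = A_{u0} \subseteq A'_{u0} = A_{u1} \subseteq A'_{u1} \subseteq A'_u \]
with the required property.

Represent $\lambda$ by its binary expansion with infinitely many zeros. Let $C_\lambda$ be the increasing union of the modules $A_u$, where $u$ runs over the prefixes of this expansion. Then $A_u \subseteq C_\lambda \subseteq A'_u$ for each such prefix. If $\lambda < \lambda'$, there is a word $u$ such that $\lambda$ begins with $u0$ and $\lambda'$ begins with $u1$. There is also a word $u'$ extending $u0$ such that $\lambda$ begins with $u'0$. Hence
\[ C_\lambda \subseteq A'_{u'0} = A_{u'1} \subseteq A'_{u'1} \subseteq A'_{u0} = A_{u1} \subseteq C_{\lambda'}. \]
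So $C_{\lambda'}/C_\lambda$ has an induced module as a subquotient. The group $\PSL_2(K)$ acts non-trivially on an induced module, because it moves the supports.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Germs of isomorphisms}\label{sec:germs}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we follow the method of \cite[\S6]{CDM}, which builds on R\"over \cite{Rover}. An isomorphism between open subgroups is realised on the boundary, and a subset of the boundary is then traced back to the deepest vertex lying above it. Our groups are not iterated wreath products, and we recover the levels of the tree only up to a bounded error. This is enough to extract a numerical invariant.

\subsection{Restricted stabilisers}

For an arc $a$ and a group $N \leq \Aut(T)$, the \textbf{restricted stabiliser} $\rist_N(a)$ consists of the elements of $N$ that fix every vertex outside $T_a$. If $a$ is the outward arc ending at $v$, we write $T_v$ and $\rist_N(v)$ instead. The set $X_v \subseteq \bd T$ of ends of $T_v$ is called a \textbf{shadow} of level $|v|$. Note that $\rist_N(v) \leq N_o^{[|v|]}$.

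\begin{lemma}\label{lem:rist}
Let $N = N_C$ for some $H$-submodule $C$ of $\FF[E]$, and let $v \neq o$. Each shadow of level $|v|+10$ contained in $X_v$ lies in a single orbit of $\rist_N(v)$.
\end{lemma}

\begin{proof}
Let $b \in t^{10}\OO$, so that $u_b \in G_o^{[10]}$. Put $h_w = u_b$ for $w \in T_{a_0}$ and $h_w = 1$ for the other vertices. By Lemma~\ref{lem:glue}, this is an atlas for an element $\rho_b \in H$. It acts as $u_b$ on $T_{a_0}$ and trivially elsewhere. By Lemma~\ref{lem:theta}(iii) we have $c(\rho_b) = 0$, so $\rho_b \in H_C$.

The conjugate $g_0^n\rho_bg_0^{-n}$ moves only subdiscs of $t^n\OO$, and hence tends to $1$ as $n \to \infty$. As $g_0 \in H_C$, it follows that $\rho_b$ lies in every open normal subgroup of $H_C$. Thus $\rho_b \in \rist_N(a_0)$. On the set $\OO$ of ends of $T_{a_0}$, the orbits of the group formed by the $\rho_b$ are the cosets of $t^{10}\OO$. The lemma follows, since $G$ normalises $N$ and is transitive on arcs.
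\end{proof}

A group of homeomorphisms of a space $X$ is \textbf{locally dense} if, for every open set $W$ and every $\xi \in W$, the orbit of $\xi$ under the elements that are trivial outside $W$ is somewhere dense. We use the following theorem; a short proof is given in \cite{BEM}.

\begin{theorem}[Rubin \cite{Rubin}]\label{thm:Rubin}
Let $U$ and $U'$ be locally dense groups of homeomorphisms of locally compact Hausdorff spaces $X$ and $X'$ without isolated points. Then every isomorphism $U \to U'$ is conjugation by a homeomorphism $X \to X'$.
\end{theorem}

An open subgroup of $N = N_C$ contains $\rist_N(v)$ for all $v$ of large enough level. By Lemma~\ref{lem:rist}, it is therefore a locally dense group of homeomorphisms of $\bd T$.

\subsection{A local invariant}

By a partition of $\bd T$ we mean a finite partition into non-empty clopen sets. If a group $U$ permutes the members of a partition $\mP$, we call $\mP$ a \textbf{$U$-partition} and write $U^{\mP}$ for the image of $U$ in $\Sym(\mP)$.

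\begin{defn}
For a compact subgroup $U$ of $\Aut(T)$, put
\[ \delta(U) = \sup_{\mathcal Q}\ \inf_{\mP}\ \frac{\log|U^{\mP}|}{|\mP|}, \]
where $\mathcal Q$ runs over all partitions of $\bd T$, and $\mP$ over the $U$-partitions refining $\mathcal Q$. For a closed subgroup $N$ of $\Aut(T)$, let $\delta_{\rm loc}(N)$ be the infimum of $\delta(U)$ over the compact open subgroups $U$ of $N$.
\end{defn}

This is a variant of Hausdorff dimension that depends only on the action of $U$ on the topological space $\bd T$. If $U' \leq U$, then $\delta(U') \leq \delta(U)$. So $\delta_{\rm loc}(N)$ can be computed from the open subgroups of any one compact open subgroup of $N$. The ball $B(o,n-1)$ has at most as many vertices as the sphere of radius $n$. Using the partitions into shadows of level $n$, we deduce that
\[ 0 \leq \delta_{\rm loc}(N) \leq \log\bigl((q+1)!\bigr). \]

\begin{lemma}\label{lem:invariant}
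If $N_C$ and $N_{C'}$ are locally isomorphic, then $\delta_{\rm loc}(N_C) = \delta_{\rm loc}(N_{C'})$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:Rubin}, an isomorphism $U \to U'$ between compact open subgroups is conjugation by a homeomorphism of $\bd T$. Corresponding open subgroups of $U$ and $U'$ then have the same value of $\delta$.
\end{proof}

\begin{prop}\label{prop:strict}
Let $N = N_C$ and $N' = N_{C'}$, and suppose that $N'$ is a proper subgroup of $N$. Then $\delta_{\rm loc}(N') < \delta_{\rm loc}(N)$.
\end{prop}

\begin{proof}
The groups $\rist_N(a)$ generate a normal subgroup of $N$, which is non-trivial by Lemma~\ref{lem:rist} and hence dense. Since $N'$ is closed, there are an arc $a$ and an element $k \in \rist_N(a)$ outside $N'$. Moreover there is a finite set $F \subseteq V$ on which $k$ agrees with no element of $N'$. Replacing $T_a$ by a larger half-tree, we may assume that $F \subseteq V_0(a) \cup \dots \cup V_j(a)$ for some $j$. Now $G$ normalises $N$ and $N'$ and is transitive on arcs. So for every vertex $w \neq o$ we can choose $k^{(w)} \in \rist_N(w)$ such that
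\begin{equation}\label{eq:witness}
k^{(w)} \text{ agrees with no element of $N'$ on } T_w \cap B(w,j).
\end{equation}

Let $U$ be an open subgroup of $N_o$, and put $U' = U \cap N'$. Choose $n \geq 1$ with $N_o^{[n]} \leq U$. Then $\rist_N(v) \leq U$ whenever $|v| \geq n$. Let $\mP$ be any $U$-partition refining the partition into shadows of level $n+10+j$. For $Y \in \mP$, let $v(Y)$ be the vertex of maximal level such that $Y \subseteq X_{v(Y)}$. The map $Y \mapsto v(Y)$ is $U$-equivariant; denote its image by $\mathcal V$.

By Lemma~\ref{lem:rist}, each shadow $X_u$ of level $n+10$ lies in one $U$-orbit. The members of $\mP$ contained in $X_u$ are thus $U$-translates of each other, and their vertices all have the same level. As these members cover $X_u$, the set $\mathcal V \cap T_u$ consists of all the descendants of $u$ of a certain level, which is at least $n+10+j$. Let $\mathcal W$ be the set of vertices lying $j$ levels above a vertex of $\mathcal V$. Then the subtrees $T_w$ with $w \in \mathcal W$ are pairwise disjoint, and $|\mathcal V| = q^j|\mathcal W|$.

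Next we bound $|\mP|$. A set $Y \in \mP$ meets the shadows of at least two children of $v(Y)$. So, for each child $v'$ of $v(Y)$, the group $\rist_N(v') \leq U$ fixes a point of $Y$, and therefore stabilises $Y$. By Lemma~\ref{lem:rist}, the set $Y$ is a union of shadows of level $|v(Y)|+11$. Hence
\[ |\mP| \leq q^{11}|\mathcal V| = q^{11+j}|\mathcal W|. \]

For $J \subseteq \mathcal W$, put $k_J = \prod_{w \in J} k^{(w)} \in U$. We claim that the images of these elements in $U^{\mP}$ lie in distinct left cosets of $(U')^{\mP}$. Let $J_1 \neq J_2$, say with $w \in J_2 \setminus J_1$. Then $k_{J_1}\inv k_{J_2}$ agrees with $k^{(w)}$ on $T_w$. Suppose that it induces the same permutation of $\mP$ as some $k' \in U'$. Then it agrees with $k'$ on $\mathcal V$. Both elements fix $o$, so they also agree on all ancestors of vertices of $\mathcal V$, and in particular on $T_w \cap B(w,j)$. This contradicts \eqref{eq:witness}, and the claim is proved.

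It follows that $|U^{\mP}| \geq 2^{|\mathcal W|}\,|(U')^{\mP}|$, whence
\[ \frac{\log|(U')^{\mP}|}{|\mP|} \leq \frac{\log|U^{\mP}|}{|\mP|} - \frac{\log 2}{q^{11+j}}. \]
This holds for all sufficiently fine $U$-partitions $\mP$, and these are also $U'$-partitions. Therefore $\delta(U') \leq \delta(U) - q^{-11-j}\log 2$. The group $U'$ is compact and open in $N'$, and $j$ does not depend on $U$. Taking the infimum over $U$ completes the proof.
\end{proof}

We can now prove the remaining statements of the introduction.

\begin{proof}[Proof of Theorem~\ref{thmi:Correspondence}]
The first assertion is Proposition~\ref{prop:NC}(i) and (ii). Suppose that $C \subseteq C'$ and that $\PSL_2(K)$ acts non-trivially on $C'/C$. By Proposition~\ref{prop:NC}(iii), the group $N_{C'}$ is a proper subgroup of $N_C$. By Proposition~\ref{prop:strict} and Lemma~\ref{lem:invariant}, the two groups are not locally isomorphic.
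\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmi:Main}]
Put $N_\lambda = N_{C_\lambda}$, with $C_\lambda$ as in Corollary~\ref{cor:chain}. Properties (i), (ii) and (iii) follow from Theorem~\ref{thmi:Correspondence} and Lemma~\ref{lem:prop}. The second countable group $\Aut(T)$ has at most $2^{\aleph_0}$ closed subsets, which gives the last sentence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cori}]
(i) For $d \geq 6$, countability is part of Radu's classification \cite{Radu}. For $d = 3, 4, 5$, apply Theorem~\ref{thmi:Main} with $q = d-1$. The local action of $N_\lambda$ at each vertex contains $\PSL_2(\FF_q)$ acting on the projective line, and this group is $\Sym(3)$, $\Alt(4)$ and $\Alt(5)$ respectively.

(ii) Take $q = 2$. The groups $N_\lambda$ are non-discrete and transitive on edges, since they contain $\PSL_2(K)$. So they are cocompact in $\Aut(T)$ and compactly generated (see \cite[\S2]{CDM}), and they belong to $\mS$. Every group in $\mS_T$ has the Howe--Moore property, by \cite[Theorem~4.2]{BM2}.
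\end{proof}

\begin{remark}
Let $k \geq 1$. The group $N_\lambda$ contains $\PSL_2(K)$ and, being topologically simple, preserves the bipartition of $T$. Its $k$-closure is therefore determined by the permutation groups that the stabilisers of $o$ and $o'$ induce on $B(o,k)$ and $B(o',k)$. There are finitely many possibilities for these. Hence all but countably many of the groups $N_\lambda$ differ from each of their $k$-closures: although they are built inside a group defined on balls of radius $10$, they are not themselves defined by conditions on balls of any fixed radius.
\end{remark}

\end{document}
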